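\documentclass[letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Lo}{\mathsf{Lo}}
\newcommand{\Hi}{\mathsf{Hi}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\OSD}{\textsc{OnlineSetDisj}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Online Set Disjointness Beyond Every Linear Tradeoff,\\
with Applications to Range Queries for Permutation Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
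\maketitle

\begin{abstract}
In online set disjointness, one preprocesses a family of sets of total size $N$ and is then asked whether $k$ of them have a common element. Ben-Eliezer and Even recently identified this problem as the obstacle to fast multi-rectangle queries for permutation patterns. A table of all answers takes about $N^k$ space, and the classical way to save a factor of $N^{\eps}$ costs query time $N^{\eps/k}$. This linear relation between the two exponents was conjectured to be optimal [Goldstein, Kopelowitz, Lewenstein, and Porat, WADS 2017].

We show that no linear relation holds, whatever its slope: the query exponent can be almost quadratic in $\eps$. Our data structures are deterministic, and our main results are as follows.

\begin{enumerate}
\item \textbf{Set disjointness:} For every fixed $k$ and all small $\eps$, after $\tO(N^{k-\eps})$ preprocessing time we return the size of any $k$-wise intersection in time $\tO(N^{O(\eps^2\log^2(1/\eps))})$. In particular, \emph{polylogarithmic} query time is possible with preprocessing time $N^k/2^{\Omega(\sqrt{\log N/\log\log N})}$.

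\item \textbf{Thin matrix products:} The main tool is a data structure for the entries of an $n\times D\times n$ product. The recent data structure of Alman and Vassilevska Williams saves a power of $D$ in the preprocessing. For small $D$, ours saves almost a power of $n$. It rests on a new bilinear identity, built from combinatorial designs.

\item \textbf{Permutation patterns:} The same tradeoff holds for multi-rectangle detection of $132$ (with $k=2$), and for exact multi-rectangle counting of every pattern of length $k$. We also show that each of these counting problems admits $n^{k-\Omega(1)}$ preprocessing with arbitrarily small query exponent if and only if $k$-wise intersection counting does.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

A permutation $\pi:[n]\to[n]$ can be drawn as the point set $P=\{(i,\pi(i)):i\in[n]\}$. A \emph{copy} of a pattern $\sigma$ of length $k$ is a set of $k$ points of $P$ whose heights, read from left to right, are ordered like $\sigma$. Ben-Eliezer and Even~\cite{BE26} study copies through range queries. After $P$ is preprocessed, a \emph{multi-rectangle query} $(R_1,\dots,R_k)$ asks about the copies whose $j$-th point lies in the axis-parallel rectangle $R_j$, for every $j$. A \emph{detection} query asks whether there is such a copy, and a \emph{counting} query asks how many there are. They found that the cost of these queries is controlled by a problem with no geometry in it.

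\begin{problem}[$k$-\OSD]
Preprocess a family $\FF$ of nonempty sets of total size $N$. A query names $S_1,\dots,S_k\in\FF$ and asks whether $S_1\cap\dots\cap S_k$ is empty. In the \emph{counting version}, it asks for the size of this intersection.
\end{problem}

Specifically, multi-rectangle detection of $132$ is equivalent to $2$-\OSD, and $k$-\OSD{} reduces to detecting the pattern $\sigma_k=(1,k+1,k,\dots,2)$ in vertical slabs~\cite{BE26}. For counting, the obstacle is present already for the pattern $12$~\cite{DKPV20}. To learn the complexity of these range queries, we therefore have to learn the complexity of set disjointness. That question is important in its own right, since set disjointness is a standard source of conditional lower bounds for distance oracles, text indexes and database queries~\cite{PR14,KPP16,GKLP17,BCM25}.

The classical data structure stores the answers for all tuples of sets larger than $T$, and answers any other query by scanning a small set. It has query time $\tO(T)$ and space $O(N+(N/T)^k)$~\cite{CP10,GKLP17}. The \emph{strong set disjointness conjecture} of Goldstein, Kopelowitz, Lewenstein, and Porat~\cite{GKLP17} asserts that this is optimal up to polylogarithmic factors, and it is still used as a hypothesis~\cite{BCF26}. For $k=2$, Kopelowitz and Vassilevska Williams~\cite{KV20} obtain preprocessing time $\tO(N^{2-\eps})$ with query time $\tO(N^{(\omega-1)\eps/2})$ for small $\eps$, where $\omega$ is the matrix multiplication exponent. The lower bound derived from the (now refuted) 3SUM hypothesis was query time $N^{\eps/2-o(1)}$~\cite{KPP16}. All of these bounds have the same shape, which suggests the following question.
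\begin{center}
\emph{Must the query exponent grow linearly with the saving in the preprocessing exponent?}
\end{center}

\subsection{Our Contributions}

The answer is no, for every $k$. Throughout the paper, logarithms are to base $2$, $\tO$ hides factors polylogarithmic in the input size, and
\[
q(\eps)=\eps^2\log^2(1/\eps).
\]
The parameter $\eps$ may depend on the input size. The hidden factors do not depend on $\eps$.

\begin{theorem}[Set Disjointness]\label{thm:osd}
For every $k\ge2$ there are constants $C,\eps_0>0$ with the following property. For every $\eps\in[1/\log N,\eps_0]$, the counting version of $k$-\OSD{} has a deterministic data structure with preprocessing time and space $\tO(N^{k-\eps})$ and query time $\tO(N^{Cq(\eps)})$.
\end{theorem}

Two choices of $\eps$ are worth stating separately. For the first, take a constant $\eps$ with $aCq(\eps)<\eps/2$. For the second, take $\eps=1/\sqrt{\log N\log\log N}$, so that $N^{q(\eps)}\le\log N$.

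\begin{corollary}\label{cor:osd}
Fix $k\ge2$. The counting version of $k$-\OSD{} has deterministic data structures with the following bounds.
\begin{enumerate}
\item For every constant $a>0$: preprocessing time $S$ and query time $T$ with $S\cdot T^a\le N^{k-\Omega(1)}$.
\item Query time $\tO(1)$ and preprocessing time $N^k/2^{\Omega(\sqrt{\log N/\log\log N})}$.
\end{enumerate}
\end{corollary}

Thus the strong conjecture, which is the bound $S\cdot T^k=\tilde\Omega(N^k)$, cannot be repaired by changing the power of $T$. It also fails at polylogarithmic query time, and by far more than a polylogarithmic factor.

Theorem~\ref{thm:osd} comes from a data structure for the entries of a thin matrix product.

\begin{theorem}[Thin Products]\label{thm:thin}
There is an absolute constant $C_0$ with the following property. Let $X\in\Z^{n_1\times D}$ and $Y\in\Z^{n_2\times D}$ have entries of absolute value $(n_1n_2)^{O(1)}$. Put $n=\min(n_1,n_2)$ and $\rho=\log n/\log D$, and let $2\le D\le\Delta\le n^{1/C_0}$. After deterministic preprocessing in time $\tO(n_1n_2/\Delta)$, any entry of $XY^{\top}$ can be computed in time
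\[
\tO\bigl(\Delta^{C_0\log^2\rho/\rho}\bigr).
\]
\end{theorem}

For $\Delta=n^{\eps}$, the query time is $\tO(D^{C_0\eps\log^2\rho})$. For example, if $D=2^{\sqrt{\log n}}$, then query time $D^{0.01}$ is possible while saving a factor of $n^{\Omega(1/(\log\log n)^2)}$, which exceeds every power of $D$.

\paragraph{Range queries for patterns.}
A \emph{separated $\sigma_k$-query} is a detection query $(I_1,I_1,I_2,\dots,I_k)$ for $\sigma_k$, in which $I_1,\dots,I_k$ are disjoint vertical slabs ordered from left to right. These are the queries to which~\cite{BE26} reduce $k$-\OSD.

\begin{theorem}[Patterns]\label{thm:ppm}
For every $k\ge2$ there are constants $C,\eps_0>0$ such that, for every $\eps\in[1/\log n,\eps_0]$, each of the following can be answered deterministically in time $\tO(n^{Cq(\eps)})$:
\begin{enumerate}
\item multi-rectangle detection queries for $132$, after $\tO(n^{2-\eps})$ preprocessing time;
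\item separated $\sigma_k$-queries, after $\tO(n^{k-\eps})$ preprocessing time;
\item multi-rectangle counting queries for any pattern of length $k$, after $\tO(n^{k-\eps})$ preprocessing time.
\end{enumerate}
\end{theorem}

The third item includes range inversion counting. Our last result shows that $n^k$ is the right benchmark for the second and third items. Call a problem with input size $N$ \emph{$k$-easy} if there is an $\eps>0$ such that, for every $\delta>0$, it has a data structure with preprocessing time $O(N^{k-\eps})$ and query time $O(N^{\delta})$. The \emph{$k$-set disjointness conjecture}~\cite{GKLP17,BCM25} says that $k$-\OSD{} is not $k$-easy.

\begin{theorem}[Equivalences]\label{thm:equiv}
Let $k\ge2$.
\begin{enumerate}
\item Separated $\sigma_k$-queries are $k$-easy if and only if $k$-\OSD{} is.
\item For every pattern of length $k$, multi-rectangle counting is $k$-easy if and only if the counting version of $k$-\OSD{} is.
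\end{enumerate}
\end{theorem}

The ``only if'' direction of the first item is due to~\cite{BE26}.

\paragraph{What we do not prove.}
For fixed $\eps$, our query time is still a power of $N$. We therefore do not refute the $k$-set disjointness conjecture itself. We show that if it holds, then $\delta$ must be almost quadratically smaller than $\eps$. Our constant $\eps_0$ is very small, and we obtain nothing for near-linear preprocessing.

\subsection{Recent Progress on Thin Matrix Products}

The closest earlier work is the refutation of the 3SUM and APSP hypotheses by Alman and Vassilevska Williams~\cite{AV26}. For $D\le n^{1/18}$, they preprocess an $n\times D\times n$ product in time $O(n^2/D^{0.063})$ and return any entry in time $O(D^{0.437})$. More generally, for $D\le n^{0.12}$ and every $\theta>0$, they obtain query time $O(D^{\theta})$ with preprocessing time $O(n^2/D^{\gamma})$ for some $\gamma>0$. Majdoddin~\cite{Maj26} extends the range to $D\le n^{0.172}$.

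Combined with the usual separation of frequent and rare elements, these bounds already violate the strong conjecture by a polynomial factor, so we do not claim the first such violation. Our contribution is the change from a linear to an almost quadratic exponent. The two results are complementary. Theirs covers much larger $D$, and it saves a power of $D$. Ours requires small $D$, but its saving hardly deteriorates as $D$ shrinks.

\subsection{Technical Overview}

\paragraph{Shared and private products.}
We take the following plan from~\cite{AV26}. Write each wanted inner product as a sum of products of two kinds. A \emph{shared} product occurs in many outputs, so all shared products can be stored. A \emph{private} product is computed at query time, so each output should have few of them. One then iterates the identity, and stores a term once it has been shared sufficiently often. In~\cite{AV26} the identity is that of Sch\"onhage~\cite{Sch81}. We use a different one.

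\paragraph{Many matrix products in one table.}
Consider $L$ matrix products, and a grid with $L$ chosen directions in which every line has $M$ points. The rows and the columns of the $\ell$-th product are indexed by the lines in direction $\ell$. A row and a column thus determine an $M\times M$ box in the square of the grid.

We write each row vector into the high frequencies of its boxes, and add up the results for all $L$ products. This gives a single function $A$. The columns give a function $B$, and the shared table is the pointwise product $AB$. By Parseval's identity, the sum of $AB$ over a box is the wanted inner product plus interference from the other $L-1$ products.

We arrange that the interference in $A$ has low frequency along one side of the box, and that the interference in $B$ has low frequency along the other side. The two then meet only in a small corner of the spectrum. However large $L$ is, the total interference is an inner product one ninth as long as the original. These are the private products.

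\paragraph{Exponentially many directions.}
If we demand that the interference have frequency zero, we can use the coordinate directions, and we essentially recover a slice of a tensor power of Sch\"onhage's identity. Then $L$ is only logarithmic in the size of the grid. By allowing low nonzero frequencies, we can use the indicator vectors of sets with small pairwise intersections. This gives $L=2^M$ directions in a grid of size $2^{O(M\log M)}$. Reading a box costs $M^2$ probes, while sharing saves a factor that is \emph{exponential} in $M$.

\paragraph{Where the square comes from.}
Suppose that $D=n^{\eps}$ and that we want to save a factor of $n^{\eps}$. Each application of the identity shortens the vectors by a constant factor, so the recursion has depth $O(\eps\log n)$. Each level uses $O(M\log M)$ bits of the row and column indices, so we can afford $M\approx1/(\eps\log(1/\eps))$. To reach the desired saving, a term must be shared $t\approx\eps\log n/M$ times. The query time is $M^{O(t)}=n^{O(q(\eps))}$.

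\paragraph{From products to sets and patterns.}
Set disjointness and pattern counting both count tuples that satisfy a condition on the order of their coordinates. We cut the number line into buckets. The tuples with two coordinates in the same bucket are rare and can be stored. The number of all other tuples is an entry of a thin product.

\subsection{Related Work}

\paragraph{Set disjointness.}
The conjecture that constant query time needs nearly quadratic space appears in~\cite{CP10,PR14}. The strong form and the versions for $k$ sets are from~\cite{GKLP17}. Bringmann, Carmeli, and Mengel~\cite{BCM25} derived the $k$-set disjointness conjecture from the Zero-Weight Clique hypothesis, which was refuted in~\cite{AV26}. None of our results uses a hypothesis.

\paragraph{Sources of our tools.}
Set systems with small intersections are the designs of Nisan and Wigderson~\cite{NW94}, and we build ours by the Gilbert--Varshamov argument. Isolating one character by restricting to a line in $\Z_M^r$ is the decoding principle of matching vector codes~\cite{Efr12}, in particular those built from bounded families~\cite{DGY11}. We use this principle to recover a constant fraction of the spectrum of a line, and we apply it to both factors of a product. The bucketing in Section~\ref{sec:order} follows Matou\v{s}ek's dominance algorithm~\cite{Mat91}.

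\section{Preliminaries}

We work on a word RAM with words of logarithmic length. Set elements and coordinates are integers of polynomial size. Dictionaries are sorted arrays. Every bound on preprocessing time also bounds the space.

\subsection{Range Trees}\label{ssec:trees}

We use range trees in their standard form~\cite{dBCKO08}. In $\tO(n)$ time one builds a family of \emph{canonical subsets} of $P$, of total size $\tO(n)$. The points in any rectangle are a disjoint union of $\tO(1)$ canonical subsets, which can be found in $\tO(1)$ time. In the one-dimensional version, every vertical slab is a disjoint union of $O(\log n)$ \emph{canonical slabs}, and the canonical slabs contain $O(n\log n)$ points in total.

\subsection{Roots of Unity}

For a power of two $M\ge2$ and an odd integer $\mu\ge3$, let $\K=\Z_\mu[z]/(z^{M/2}+1)$, and let $\zeta$ be the class of $z$. Then $\Z_\mu\subseteq\K$, the element $M$ is invertible, and $\zeta^{M/2}=-1$. A ring operation costs $O(M^2)$ operations modulo $\mu$. For vectors over any ring, $\ip{u}{v}$ denotes $\sum_i u_iv_i$.

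\begin{fact}\label{fact:orth}
The sum $\sum_{s\in\Z_M}\zeta^{js}$ equals $M$ if $j\equiv0\pmod M$, and equals $0$ otherwise.
\end{fact}
\begin{proof}
The first case is clear. Otherwise, since $M$ is a power of two, there is an $s_0$ with $js_0\equiv M/2\pmod M$. Shifting $s$ by $s_0$ shows that the sum equals its own negative. It vanishes because $2$ is invertible.
\end{proof}

\section{The Sharing Identity}\label{sec:identity}

Fix a power of two $M\ge16$, and set
\begin{gather*}
L=2^M,\qquad r=256M,\qquad G=\Z_M^r,\qquad H=L|G|,\\
\Lo=\{0,\dots,M/4-1\},\qquad \Hi=\{M/4,\dots,M-1\},\qquad d=|\Hi|=3M/4.
\end{gather*}
The outputs of the identity are indexed by $\Xi=[L]\times G\times G$, and its shared products by $\Omega=(\Z_M\times G)^2$. Since $M^2\le2^{M/2}$, we have
\begin{equation}\label{eq:sizes}
|\Omega|/|\Xi|=M^2/L\le2^{-M/2}\qquad\text{and}\qquad|\Omega|+|\Xi|\le H^2.
\end{equation}
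The goal of this section is the following lemma.

\begin{lemma}[Sharing Identity]\label{lem:identity}
There are sets $\Bx(\xi)\subseteq\Omega$, for $\xi\in\Xi$, each of size $M^2$, with the following property. Let $E\ge1$, and let $x=(x_{\ell,\alpha})_{\ell\in[L],\alpha\in G}$ and $y=(y_\beta)_{\beta\in G}$ be families of vectors in $\K^{d^2E}$. From $x$ alone one can compute vectors
\[
A(\omega)\in\K^E\quad(\omega\in\Omega)\qquad\text{and}\qquad A'(\xi)\in\K^{(M/4)^2E}\quad(\xi\in\Xi),
\]
and from $y$ alone one can compute vectors $B(\omega)$ and $B'(\xi)$ of the same lengths, such that for every $\xi=(\ell,\alpha,\beta)\in\Xi$,
\begin{equation}\label{eq:identity}
\ip{x_{\ell,\alpha}}{y_\beta}
=\frac1{M^2}\sum_{\omega\in\Bx(\xi)}\ip{A(\omega)}{B(\omega)}\;-\;\ip{A'(\xi)}{B'(\xi)}.
\end{equation}
Computing all of these vectors takes $H^2E\cdot M^{O(1)}$ operations. After a one-time setup of $H^2M^{O(1)}$ operations, any $\Bx(\xi)$ can be listed in $M^{O(1)}$ operations.
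\end{lemma}

\subsection{Directions and Frequencies}

\begin{lemma}\label{lem:design}
In time $2^{9M}M^{O(1)}$ one can construct vectors $v_\ell,w_{\ell,a}\in\{0,1\}^r$, for $\ell\in[L]$ and $a\in\Hi$, such that over the integers
\[
\ip{w_{\ell,a}}{v_\ell}=a\qquad\text{and}\qquad\ip{w_{j,a}}{v_\ell}\in\Lo\quad\text{for all }j\ne\ell.
\]
\end{lemma}
\begin{proof}
Say that two strings in $[256]^M$ \emph{conflict} if they agree in at least $M/4$ positions. A string conflicts with at most $\binom{M}{M/4}256^{3M/4}\le2^{7M}$ strings, itself included. There are $2^{8M}$ strings, so a greedy scan finds $L=2^M$ pairwise nonconflicting strings $c_1,\dots,c_L$ in the stated time.

Index the $r$ coordinates by $[M]\times[256]$. Let $v_\ell$ be the indicator vector of $\{(i,c_\ell(i)):i\le M\}$, and let $w_{\ell,a}$ be the indicator vector of $\{(i,c_\ell(i)):i\le a\}$. Then $\ip{w_{j,a}}{v_\ell}$ is the number of positions $i\le a$ in which $c_j$ and $c_\ell$ agree. This number is $a$ if $j=\ell$, and is less than $M/4$ otherwise.
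\end{proof}

\subsection{Proof of Lemma~\ref{lem:identity}}

\paragraph{Lines and boxes.}
For $\ell\in[L]$ and $\alpha\in G$, the \emph{$\ell$-line with label $\alpha$} consists of the $M$ points
\[
p_{\ell,\alpha}(s)=(s,\ \alpha+sv_\ell)\in\Z_M\times G,\qquad s\in\Z_M.
\]
A point $p=(s,g)$ lies on exactly one $\ell$-line, and the label of that line is $\lambda_\ell(p)=g-sv_\ell$. For $\xi=(\ell,\alpha,\beta)$, let
\[
\Bx(\xi)=\{(p_{\ell,\alpha}(s),\,p_{\ell,\beta}(s')):s,s'\in\Z_M\}.
\]
For $j\in[L]$ and $a\in\Hi$, define $\chi_{j,a}(s,g)=\zeta^{\ip{w_{j,a}}{g}}$. On a line, this function satisfies
\begin{equation}\label{eq:line}
\chi_{j,a}(p_{\ell,\alpha}(s))=\zeta^{\ip{w_{j,a}}{\alpha}}\cdot\zeta^{s\ip{w_{j,a}}{v_\ell}}.
\end{equation}
By Lemma~\ref{lem:design}, its frequency $\ip{w_{j,a}}{v_\ell}$ in $s$ equals $a$ if $j=\ell$, and lies in $\Lo$ if $j\ne\ell$.

\paragraph{Encoding.}
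Split each vector $u\in\K^{d^2E}$ into pieces $u[a,b]\in\K^E$ indexed by $(a,b)\in\Hi\times\Hi$. For $(p,p')\in\Omega$, define
\begin{align}
A(p,p')&=\sum_{j\in[L]}\ \sum_{a,b\in\Hi}\chi_{j,a}(p)^{-1}\,\chi_{j,b}(p')\;x_{j,\lambda_j(p)}[a,b],\label{eq:A}\\
B(p,p')&=\sum_{j\in[L]}\ \sum_{a,b\in\Hi}\chi_{j,a}(p)\,\chi_{j,b}(p')^{-1}\;y_{\lambda_j(p')}[a,b].\label{eq:B}
\end{align}
Now fix $\xi=(\ell,\alpha,\beta)$. Write $A_\xi(s,s')$ and $B_\xi(s,s')$ for the values of $A$ and $B$ at $(p_{\ell,\alpha}(s),p_{\ell,\beta}(s'))$. For $a,b\in\Z_M=\Lo\cup\Hi$, let
\[
\hat A[a,b]=\frac1{M^2}\sum_{s,s'}\zeta^{as-bs'}A_\xi(s,s'),
\qquad
\hat B[a,b]=\frac1{M^2}\sum_{s,s'}\zeta^{-as+bs'}B_\xi(s,s').
\]
Let $A'(\xi)$ be the concatenation of the vectors $\hat A[a,b]$ over $(a,b)\in\Lo\times\Lo$, and define $B'(\xi)$ from $\hat B$ in the same way.

\paragraph{Correctness.}
Expanding the definitions and applying Fact~\ref{fact:orth} to the sums over $a$ and $b$ gives Parseval's identity,
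\begin{equation}\label{eq:parseval}
\sum_{a,b\in\Z_M}\ip{\hat A[a,b]}{\hat B[a,b]}=\frac1{M^2}\sum_{\omega\in\Bx(\xi)}\ip{A(\omega)}{B(\omega)}.
\end{equation}
We determine the contribution of each $j$ to $\hat A$ and $\hat B$.

First let $j=\ell$. On the box we have $\lambda_\ell(p)=\alpha$ and $\lambda_\ell(p')=\beta$. Put $\kappa_{a,b}=\zeta^{\ip{w_{\ell,b}}{\beta}-\ip{w_{\ell,a}}{\alpha}}$. By~\eqref{eq:line}, the terms with $j=\ell$ in $A_\xi(s,s')$ and in $B_\xi(s,s')$ are, respectively,
\[
\sum_{a,b\in\Hi}\zeta^{-as+bs'}\kappa_{a,b}\,x_{\ell,\alpha}[a,b]
\qquad\text{and}\qquad
\sum_{a,b\in\Hi}\zeta^{as-bs'}\kappa_{a,b}^{-1}\,y_\beta[a,b].
\]
For $(a,b)\in\Hi\times\Hi$, they contribute $\kappa_{a,b}\,x_{\ell,\alpha}[a,b]$ to $\hat A[a,b]$ and $\kappa_{a,b}^{-1}\,y_\beta[a,b]$ to $\hat B[a,b]$. They contribute nothing to the other coefficients.

Next let $j\ne\ell$. A term of~\eqref{eq:A} depends on $p'$ only through $\chi_{j,b}(p')$. On the box, it is therefore a function of $s$ multiplied by $\zeta^{fs'}$ for some $f\in\Lo$. By Fact~\ref{fact:orth}, it contributes only to coefficients of $\hat A$ whose second index lies in $\Lo$. Likewise, a term of~\eqref{eq:B} depends on $p$ only through $\chi_{j,a}(p)$. On the box it is $\zeta^{fs}$, for some $f\in\Lo$, multiplied by a function of $s'$. It contributes only to coefficients of $\hat B$ whose first index lies in $\Lo$.

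Altogether, the four parts of the spectrum are as follows.
\[
\begin{array}{c|cc}
 & b\in\Lo & b\in\Hi\\\hline
a\in\Lo & \text{the entries of }A'(\xi)\text{ and }B'(\xi) & \hat A[a,b]=0\\[2pt]
a\in\Hi & \hat B[a,b]=0 & \hat A[a,b]=\kappa_{a,b}\,x_{\ell,\alpha}[a,b],\quad \hat B[a,b]=\kappa_{a,b}^{-1}\,y_\beta[a,b]
\end{array}
\]
Hence the left side of~\eqref{eq:parseval} equals $\ip{x_{\ell,\alpha}}{y_\beta}+\ip{A'(\xi)}{B'(\xi)}$, which proves~\eqref{eq:identity}.

\paragraph{Running time.}
The setup is Lemma~\ref{lem:design}, and $2^{9M}\le H^2$. Evaluating~\eqref{eq:A} and~\eqref{eq:B} directly takes $|\Omega|LE\cdot M^{O(1)}$ operations, and $|\Omega|L\le H^2M^2$. The vectors $A'(\xi)$ and $B'(\xi)$ take a further $|\Xi|E\cdot M^{O(1)}$ operations. \qed

\section{A Data Structure for Thin Products}\label{sec:thin}

In this section we prove Theorem~\ref{thm:thin}. We first give a data structure with two free parameters: the line length $M$, and the number $t$ of times that a term is shared before it is stored.

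\begin{proposition}\label{prop:ds}
Let $X$ and $Y$ be integer matrices with $n_1$ and $n_2$ rows, $D\ge2$ columns, and entries of absolute value $(n_1n_2)^{O(1)}$. Let $m=\lceil\log D\rceil$, let $t\ge1$ be an integer, and let $M$ and $H$ be as in Section~\ref{sec:identity}. If $n_1,n_2\ge H^m$, then the entries of $XY^\top$ have a deterministic data structure with preprocessing time and query time, respectively,
\[
\tO\bigl(n_1n_2D^2\,2^{-Mt/2}+(n_1+n_2)DH^{2m}\bigr)
\qquad\text{and}\qquad
\tO\Bigl(\bigl(3M^2(1+m/t)\bigr)^t\Bigr).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:thin} using Proposition~\ref{prop:ds}]
Take $C_0=2^{21}$, so that $\rho\ge2^{21}$. Let $M$ be the largest power of two that is at most $\rho/(2^{12}\log\rho)$, and let $t=\lceil6\log\Delta/M\rceil$. Then
\[
16\le M\le\rho\le\log n,\qquad M\log M\le\rho/2^{12},\qquad M>\rho/(2^{13}\log\rho).
\]
Since $\log H\le257M\log M$ and $m\le2\log D$, we have
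\[
\log H^{2m}\le1028\log D\cdot\rho/2^{12}\le\tfrac12\log n.
\]
In particular, the proposition applies.

We have $D^22^{-Mt/2}\le\Delta^2/\Delta^3$, so the first preprocessing term is at most $n_1n_2/\Delta$. The second is at most $(2n_1n_2/n)\cdot\Delta\sqrt n$, which is at most $2n_1n_2/\Delta$ because $\Delta^2\le\sqrt n$.

Finally, $D\le\Delta$ gives $m/t\le M/3$, and so $3M^2(1+m/t)\le M^4$. Up to polylogarithmic factors, the query time is at most
\[
M^{4t}\le M^4\,\Delta^{24\log M/M}\le(\log n)^4\,\Delta^{C_0\log^2\rho/\rho}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ds}]
Choose an odd $\mu=(n_1n_2)^{O(1)}$ larger than twice the absolute value of every possible entry of $XY^\top$. It suffices to compute the entries in $\K$. The assumption $n_1\ge H^m$ gives $M,m\le\log n_1$, so a ring operation takes $\tO(1)$ time. Add zero rows so that $n_1$ and $n_2$ are multiples of $H^m$. This at most doubles each of them.

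\paragraph{Preprocessing.}
We build a tree. Each node holds two matrices over $\K$ with the same number $D'$ of columns, which we call its \emph{dimension}, and it represents all inner products between their rows. Each node also has a \emph{budget}. The root holds $(X,Y)$ and has budget $t$. There are three kinds of nodes.
\begin{enumerate}
\item A node with budget $0$ is a \emph{table leaf}. We compute all its inner products directly and store them.
\item A node with positive budget and $D'\le M^2$ is a \emph{short leaf}. We store its two matrices.
\item Every other node is \emph{internal}, and is processed as follows.
\end{enumerate}
Let $E=\lceil D'/d^2\rceil$, and pad all rows with zeros to length $d^2E$. Cut the first matrix into bands of $H$ rows, and index the rows in a band by $[L]\times G$. Cut the second matrix into bands of $|G|$ rows, and index the rows in a band by $G$. Apply Lemma~\ref{lem:identity} to each band separately. Band $I$ of the first matrix yields vectors $A_I(\omega)$ and $A'_I(\xi)$. Band $J$ of the second yields $B_J(\omega)$ and $B'_J(\xi)$. The node gets the following children.
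\begin{itemize}
\item For each $\omega\in\Omega$, a \emph{shared child} whose matrices have rows $(A_I(\omega))_I$ and $(B_J(\omega))_J$. Its budget is one less than that of its parent.
\item For each $\xi\in\Xi$, a \emph{private child} whose matrices have rows $(A'_I(\xi))_I$ and $(B'_J(\xi))_J$. Its budget equals that of its parent.
\end{itemize}
At an internal node we have $D'>M^2$, so every child has dimension at most
\[
(M/4)^2E\le\frac{D'}{9}+\frac{M^2}{16}\le\frac{D'}{4}.
\]
Thus the tree has depth at most $m$. At each level the two row counts are divided by $H$ and by $|G|$. Since $|G|$ divides $H$, the padding ensures that all bands are full.

\paragraph{Queries.}
At a table leaf we look up the answer. At a short leaf we compute it with $O(M^2)$ ring operations. At an internal node, suppose that the query consists of row $(\ell,\alpha)$ of band $I$ and row $\beta$ of band $J$, and put $\xi=(\ell,\alpha,\beta)$. We recursively request entry $(I,J)$ from the $M^2$ shared children in $\Bx(\xi)$ and from the private child $\xi$. Identity~\eqref{eq:identity}, applied to bands $I$ and $J$, combines these values into the correct answer.

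\paragraph{Preprocessing time.}
By~\eqref{eq:sizes}, every node has at most $H^2$ children, so there are $O(H^{2(m-1)})$ internal nodes. Each has at most $n_1+n_2$ bands, and a band is processed in $\tO(H^2D)$ time. Constructing the matrices of all nodes therefore takes $\tO((n_1+n_2)DH^{2m})$ time.

It remains to bound the work at the table leaves. The \emph{area} of a node is the product of its two row counts. The \emph{signature} of a node is the word over $\{\mathsf s,\mathsf p\}$ that records which steps on the path from the root are shared and which are private. Every child has a $1/|\Xi|$ fraction of the area of its parent. Hence the private children of a node together have the same area as the node. By~\eqref{eq:sizes}, its shared children together have at most $2^{-M/2}$ times that area.

It follows that the nodes with a given signature containing $t$ letters $\mathsf s$ have total area at most $n_1n_22^{-Mt/2}$. The signature of a table leaf contains exactly $t$ such letters and ends with one, so it is determined by their positions. There are thus at most $2^m\le2D$ such signatures. Each table entry takes $\tO(D)$ time, for a total of $\tO(n_1n_2D^22^{-Mt/2})$.

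\paragraph{Query time.}
A query spends $\tO(1)$ time at each node that it visits. For a signature with $j$ letters $\mathsf s$, it visits at most $M^{2j}$ nodes, and $j\le t$. A signature is determined by its length and the positions of these letters. The number of signatures is therefore at most
\[
(m+1)\sum_{j\le t}\binom mj\le(m+1)\binom{m+t}{t}\le(m+1)\bigl(3(1+m/t)\bigr)^t.
\]
Multiplying by $M^{2t}$ gives the stated bound.
\end{proof}

\section{From Thin Products to Set Disjointness}\label{sec:order}

We prove Theorem~\ref{thm:osd} in a more general form, which also covers our applications. Fix $k\ge2$ and $h\ge1$. An \emph{order predicate} $\Phi$ is a property of $k$-tuples of points in $\Z^h$ that depends only on the outcomes ($<$, $=$ or $>$) of the comparisons among their $kh$ coordinates.

\begin{problem}[Order Queries]
Preprocess a family $\FF$ of nonempty subsets of $\Z^h$ of total size $N$. A counting query names $S_1,\dots,S_k\in\FF$ and asks for the number $\#_\Phi(S_1,\dots,S_k)$ of tuples in $S_1\times\dots\times S_k$ that satisfy $\Phi$. A detection query asks whether this number is positive.
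\end{problem}

\begin{theorem}\label{thm:order}
For every order predicate there are constants $C,\eps_0>0$ such that, for every $\eps\in[1/\log N,\eps_0]$, counting queries can be answered deterministically in time $\tO(N^{Cq(\eps)})$ after $\tO(N^{k-\eps})$ preprocessing time.
\end{theorem}

Theorem~\ref{thm:osd} is the case in which $h=1$ and $\Phi$ says that all $k$ numbers are equal. To prove Theorem~\ref{thm:order}, we replace points by a small number of types.

\begin{lemma}[Bucketing]\label{lem:bucket}
Let $2\le\Delta\le N$. In time $\tO(N^k/\Delta+\Delta^{hk})$ one can assign to each input point a type from a set $\Theta$ of size $O(\Delta^h)$, tabulate a function $\varphi:\Theta^k\to\{0,1\}$, and build a dictionary for a function $g:\FF^k\to\Z_{\ge0}$, such that
\begin{equation}\label{eq:bucket}
\#_\Phi(S_1,\dots,S_k)=g(S_1,\dots,S_k)+\sum_{\theta\in\Theta^k}\varphi(\theta)\prod_{j=1}^kc(S_j,\theta_j).
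\end{equation}
Here $c(S,\vartheta)$ is the number of points of type $\vartheta$ in $S$.
\end{lemma}

\begin{proof}
An \emph{item} is a pair $(S,p)$ with $p\in S\in\FF$, so there are $N$ items. Sort their $hN$ coordinates, keeping repetitions. Call the value at every $\lceil N/\Delta\rceil$-th position a \emph{pivot}. Each pivot is a bucket by itself, and each maximal interval of integers containing no pivot is an \emph{open} bucket. There are at most $2h\Delta+1$ buckets, and an open bucket contains at most $N/\Delta$ entries of the sorted list.

The \emph{type} of a point records the bucket of each of its coordinates and the outcomes of the comparisons among its own coordinates. Let $\Theta$ be the set of types that occur. Call a $k$-tuple of items \emph{crowded} if the items at two different positions have coordinates in the same open bucket.

There are $O(N^k/\Delta)$ crowded tuples. Indeed, after choosing the two positions, the first item and one of its coordinates, there are at most $N/\Delta$ choices for the second item and $N^{k-2}$ choices for the rest. We enumerate the crowded tuples in this way, and remove duplicates by sorting. Let $g(S_1,\dots,S_k)$ be the number of those that come from $S_1,\dots,S_k$ and satisfy $\Phi$. The dictionary stores the nonzero values of $g$.

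Whether a tuple is crowded depends only on its types. If it is not crowded, then the types determine every comparison. This holds by definition for two coordinates of the same point. Two coordinates of different points either lie in different buckets or are both equal to the same pivot. Define $\varphi(\theta)=1$ if the tuples with types $\theta$ are not crowded and satisfy $\Phi$, and $\varphi(\theta)=0$ otherwise. We tabulate $\varphi$ using one representative of each type. The sum in~\eqref{eq:bucket} then counts exactly the tuples that satisfy $\Phi$ and are not crowded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Apply Lemma~\ref{lem:bucket} with $\Delta=N^{\eps}\ge2$, and let $D=\max(|\Theta|,\lceil\Delta\rceil)$. Then $\Delta\le D\le\Delta^{c_1}$ for a constant $c_1$ that depends only on $h$. Choose $\eps_0$ small enough that $D\le N^{1/C_0}$, $D^{k+1}\le N$, and $\Delta^{hk}\le N$. Define two matrices with columns indexed by $\Theta$:
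\[
X[S_1,\theta_1]=c(S_1,\theta_1),\qquad
Y[(S_2,\dots,S_k),\theta_1]=\sum_{\theta_2,\dots,\theta_k}\varphi(\theta_1,\dots,\theta_k)\prod_{j=2}^kc(S_j,\theta_j).
\]
Their entries are at most $N^{k-1}$, and they can be computed in time $\tO(N^{k-1}D^k)\le\tO(N^k/\Delta)$. The sum in~\eqref{eq:bucket} is an entry of $XY^\top$.

Pad the matrices with zeros to sizes $N\times D$ and $N^{k-1}\times D$, and apply Theorem~\ref{thm:thin} with its saving parameter equal to $D$. The preprocessing time is $\tO(N^k/D)\le\tO(N^{k-\eps})$. Here $\rho=\log N/\log D$ lies between $1/(c_1\eps)$ and $1/\eps$. A query consists of one dictionary lookup and one matrix entry, so up to polylogarithmic factors it takes time
\[
D^{C_0\log^2\rho/\rho}=N^{C_0\log^2\rho/\rho^2}\le N^{C_0c_1^2\,q(\eps)}.\qedhere
\]
\end{proof}

Bucketing also reduces all order queries to set disjointness. We need this for Theorem~\ref{thm:equiv}.

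\begin{lemma}\label{lem:easy}
If $k$-\OSD{} is $k$-easy, then so is detection for every order predicate on $k$ points. The same implication holds for the counting versions.
\end{lemma}
\begin{proof}
Let $\eps\le1$ witness the assumption, and apply Lemma~\ref{lem:bucket} with $\Delta=N^{\eps/(2hk^2)}$. For $S\in\FF$, $j\in[k]$ and $0\le i\le\log N$, let $U(S,j,i)$ be the set of all $\theta\in\Theta^k$ such that $\varphi(\theta)=1$ and bit $i$ of $c(S,\theta_j)$ is $1$. The sum in~\eqref{eq:bucket} equals
\[
\sum_{i_1,\dots,i_k}2^{i_1+\dots+i_k}\,\Bigl|\bigcap_{j=1}^kU(S_j,j,i_j)\Bigr|.
\]
Thus $\tO(1)$ intersection sizes determine its value, and $\tO(1)$ disjointness queries determine whether it is positive.

The sets $U(S,j,i)$ have total size $\tO(N^{1+\eps/(2k)})$. Preprocessing the nonempty ones with query exponent $\delta$ takes time $\tO(N^{k-\eps/2})$, and gives query time $\tO(N^{2\delta})$. The bucketing takes time $\tO(N^k/\Delta)$. Neither preprocessing exponent depends on $\delta$.
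\end{proof}

\section{Range Queries for Permutation Patterns}\label{sec:ppm}

This section proves Theorems~\ref{thm:ppm} and~\ref{thm:equiv}. We first reduce pattern queries to order queries, and then give a reduction in the other direction.

\subsection{From Patterns to Order Queries}

\begin{lemma}\label{lem:toorder}
Consider either multi-rectangle counting for a pattern of length $k$, or separated $\sigma_k$-queries. In $\tO(n)$ time one can build an instance of order queries of size $\tO(n)$, for a fixed predicate on $k$ points in $\Z^2$, such that each pattern query is answered by $\tO(1)$ order queries and $\tO(1)$ additional time. For separated $\sigma_k$-queries, detection queries suffice.
\end{lemma}

\begin{proof}
\emph{Counting.} Let $\FF$ be the family of canonical subsets from Section~\ref{ssec:trees}. Let $\Phi(p_1,\dots,p_k)$ say that the points appear strictly from left to right and that their heights are ordered like the pattern. Split each query rectangle into canonical subsets, and add up $\#_\Phi$ over the $\tO(1)$ resulting tuples. Every copy is counted exactly once.

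\emph{Separated queries.} We seek points $p_0,p_1\in I_1$, with $p_0$ to the left of $p_1$, and points $p_j\in I_j$ for $2\le j\le k$, whose heights satisfy
\begin{equation}\label{eq:chain}
y_0<y_k<y_{k-1}<\dots<y_2<y_1.
\end{equation}
The other left-to-right conditions hold automatically. Store the heights in each canonical slab in sorted order, and split every $I_j$ into canonical slabs. We search for two kinds of copies.

Suppose that $p_0$ and $p_1$ lie in different canonical slabs $V$ and $V'$, with $V$ to the left of $V'$. For each such pair, start at the lowest point of $V$ and visit $I_k,\dots,I_2,V'$ in turn, each time taking the lowest point above the previous one. This succeeds exactly when a copy of this kind exists, and it takes $\tO(1)$ time.

Suppose instead that $p_0$ and $p_1$ lie in the same canonical slab $V$. We may take $p_0$ to be the lowest point of $V$ to the left of $p_1$. Let $W_V$ be the set of the resulting pairs $(y_0,y_1)$, as $p_1$ ranges over all points of $V$ except the leftmost. Let $U_V$ be the set of pairs $(y,y)$, where $y$ is the height of a point of $V$. Over all canonical slabs, these sets have total size $O(n\log n)$ and are computed by left-to-right scans. Condition~\eqref{eq:chain} is an order predicate on one element of $W_V$ and one element of each of $U_{V_2},\dots,U_{V_k}$, where $V_j$ is a canonical slab of $I_j$. We make one detection query for each choice of $V,V_2,\dots,V_k$ with $W_V\ne\emptyset$.
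\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ppm}]
The second and third items follow from Lemma~\ref{lem:toorder} and Theorem~\ref{thm:order}. For the first, we use the reduction of~\cite{BE26} from multi-rectangle $132$ detection to $2$-\OSD. In $\tO(n)$ time it builds set families of total size $\tO(n)$, and it answers a query with $\tO(1)$ disjointness queries and $\tO(1)$ additional time. Apply Theorem~\ref{thm:osd} to the union of these families.
\end{proof}

\subsection{From Intersection Sizes to Any Pattern}

\begin{lemma}\label{lem:hard}
Let $\sigma$ be any pattern of length $k$. Given an instance of $k$-\OSD{} of size $N$, one can build in $\tO(N)$ time a permutation of length $O(N)$ such that the size of any $k$-wise intersection is determined by $2^{k-1}$ multi-rectangle counting queries for $\sigma$.
\end{lemma}

\begin{proof}
For each position $j\in[k]$, set $S\in\FF$, and integer shift $c$ with $|c|<k$, form a block listing the values $2u+c$ for $u\in S$. Concatenate all blocks in order of nondecreasing $j$. Replace the values by their ranks, breaking ties arbitrarily. Each block occupies a vertical slab of the resulting permutation.

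Fix a query $(S_1,\dots,S_k)$ and signs $\eta\in\{-1,+1\}^{k-1}$. Put $c_1=0$ and $c_{a+1}=c_a+\eta_a$. For position $j$ of the pattern, use the slab of the block $(j,S_{\sigma(j)},c_{\sigma(j)})$. Let $F(\eta)$ be the answer to this counting query.

The slabs are ordered from left to right, and a choice of one point from each is a tuple $(u_1,\dots,u_k)\in S_1\times\dots\times S_k$. The difference $(2u_{a+1}+c_{a+1})-(2u_a+c_a)$ is odd, so tie-breaking does not affect its sign. The tuple is a copy of $\sigma$ exactly when all $k-1$ of these differences are positive. This means $u_a\le u_{a+1}$ when $\eta_a=+1$, and $u_a<u_{a+1}$ when $\eta_a=-1$. Therefore
\[
\sum_\eta\Bigl(\prod_{a<k}\eta_a\Bigr)F(\eta)
=\sum_{u_1,\dots,u_k}\ \prod_{a<k}\bigl(\mathbf 1[u_a\le u_{a+1}]-\mathbf 1[u_a<u_{a+1}]\bigr)
=|S_1\cap\dots\cap S_k|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
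Both ``if'' directions follow from Lemmas~\ref{lem:toorder} and~\ref{lem:easy}. For the ``only if'' direction of the first item, the reduction of~\cite{BE26} turns an instance of $k$-\OSD{} into a permutation of length $O(N)$, and each query into one separated $\sigma_k$-query. For the second item, use Lemma~\ref{lem:hard}.
\end{proof}

\end{document}
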